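\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30truemm]{geometry}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Endoscopic classification over function fields]
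{The Endoscopic Classification for Symplectic and Orthogonal Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Arthur's multiplicity formula for the entire discrete automorphic spectrum of the quasi-split symplectic and special orthogonal groups over any global function field of odd characteristic. There is no restriction on the rank, the ramification or the $A$-parameter. We also construct the local $A$-packets in odd characteristic and characterize them by endoscopic character relations. The proof compares trace formulas asymptotically along a sequence of regular test functions, so that no weighted orbital integral occurs. Poles of Eisenstein series replace the supplementary parameters of Arthur's induction.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Over a number field, Arthur \cite{Ar} described the discrete automorphic spectrum of a quasi-split symplectic or special orthogonal group $G$ in terms of self-dual cusp forms on general linear groups. The local results postponed in that book were supplied by Atobe, Gan, Ichino, Kaletha, M\'inguez and Shin \cite{AGIKMS}. The last remaining hypothesis, the twisted weighted fundamental lemma, has since been proved by Halleck-Dub\'e \cite{HD}.

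The goal of this paper is the same classification over function fields. For every global function field $F$ of odd characteristic we show that
\[
L^2_\disc(G(F)\bs G(\A))\cong
\bigoplus_{\psi\in\Psi_2(G)}\ \bigoplus_{\pi\in\Pi_\psi(\ep_\psi)}\pi^{\oplus m_\psi},
\]
with Arthur's parameters, sign characters and constants $m_\psi\in\{1,2\}$. In particular every member of a global packet that satisfies the sign condition is automorphic, whether or not it is generic or tempered. As in \cite{Ar}, the result for $\SO_{2n}$ is stated up to outer automorphism. We do not treat unitary groups, inner forms or characteristic $2$.

\subsection{Context}
Over function fields the parameters are better understood than the multiplicities. L.~Lafforgue \cite{LLa} proved the Langlands correspondence for $\GL_N$. V.~Lafforgue \cite{VLa} attached Galois parameters to cusp forms on any reductive group, and Genestier--Lafforgue \cite{GeL} proved semisimple local-global compatibility. For split semisimple groups, the preprints \cite{OA1,OA2} enhance these parameters to $A$-parameters, but assert neither ellipticity nor a multiplicity formula. For everywhere unramified forms see \cite{GLR,UAR}.

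For classical groups, Lomel\'i \cite{Lo} treated the lifting of globally generic cusp forms. Ganapathy--Varma \cite{GV} obtained the local Langlands correspondence for split groups in large characteristic from close local fields, and Gan--Lomel\'i \cite{GL} constructed local parameters by globalization. Labesse--Lemaire \cite{LL} established the non-invariant twisted trace formula. Arthur's proof needs the stabilized form of that formula, which \cite{LL} leaves to future work.

\subsection{Results, proofs and organization}
The local and global results are Theorems \ref{main1} and \ref{main2}. Their proofs have four parts.

Section \ref{sec.close} transports the $p$-adic theory to characteristic $p$, following the idea of Deligne, Kazhdan \cite{Ka} and \cite{GV}. To reach every odd $p$ we need bounds on depth that are uniform in the $p$-adic field. We deduce them from the formal degree formula.

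Section \ref{sec.TF} compares trace formulas. At one auxiliary place we use the $l$-th power of a regular Iwahori function, as in the work of Flicker \cite{Fl} and Labesse \cite{Lab}. The geometric side is then regular elliptic, and is stabilized by class field theory. The continuous spectrum does not vanish, but it grows more slowly in $l$ than the terms we want.

Section \ref{sec.param} shows that the discrete spectrum involves only multiplicity-free sums of self-dual Speh representations. We lengthen the summands of a parameter by taking residues of Eisenstein series, until no zero of an $L$-function can interfere. This use of Eisenstein series goes back to M{\oe}glin \cite{Moe2}.

Section \ref{sec.sign} computes the signs of two global intertwining operators. The first produces the character $\ep_\psi$. The second excludes parameters of the wrong parity; semisimple Galois parameters cannot do this, since they do not see the sign of $\tau[2]$. Both computations pass through standard modules and are modelled on the ``main diagram'' of \cite{AGIKMS}. The proofs are completed in Section \ref{sec.proof}.

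\section{The endoscopic classification}\label{sec.main}

\subsection{Groups}
All fields have characteristic different from $2$, and local fields are non-archimedean. A \emph{classical group} is one of the quasi-split groups
\[
\SO_{2n+1},\quad \Sp_{2n},\quad \SO_{2n}^\eta,
\]
where $\eta$ is a quadratic character, possibly trivial. The standard representation of its $L$-group has dimension $N=2n,2n+1,2n$, sign $-,+,+$ and determinant $1,1,\eta$, respectively. Over a global field we exclude the split $\SO_2$.

We fix pinnings and an additive character, globally if the field is global. For $\SO_{2n}$, test functions are invariant under the pinned outer automorphism at every place, and a local representation is identified with its conjugate. Let $\tl\GL_N=\GL_N\rtimes\theta$ be the coset defined by the pinned outer automorphism.

The set $\EE(G)$ of endoscopic groups consists of the ordered products
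\[
\SO_{2a+1}\times\SO_{2b+1},\qquad \Sp_{2a}\times\SO_{2b}^{\eta'},\qquad
\SO_{2a}^{\eta\eta'}\times\SO_{2b}^{\eta'}\qquad(a+b=n)
\]
in the three cases. The set $\EE(N)$ of twisted endoscopic groups consists of the groups $\SO_{2a+1}\times\SO_{2b}^\eta$ if $N=2n$. If $N=2n+1$ it consists of the groups $\SO_{2a+1}\times\Sp_{2b}$, each taken with a quadratic character $\chi$.

Each of these groups comes with an $N$-dimensional representation of its $L$-group. It is the sum of the two standard representations, that of a symplectic factor being twisted by $\eta'$ or $\chi$. A member of $\EE(N)$ is \emph{simple} if one summand is zero. Put $\kappa_N=1$ or $2$ according as $N$ is even or odd. Put $o(G)=2$ if $G=\SO_{2n}$ with $n\ge1$, and $o(G)=1$ otherwise.

\subsection{Transfer factors}\label{sec.factors}
We recall the description in \cite{W}. Let $k$ be the base field. A \emph{regular polynomial} is a monic separable polynomial $P$ of degree $2n$, with $P(\pm1)\ne0$, whose roots are stable under inversion. The algebra $K=k[y]/P$ has the involution $y\mapsto y^{-1}$, with fixed algebra $K_0$ and norm one torus $T_P$. We call $P$ \emph{elliptic} if $T_P$ is anisotropic.

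The conjugacy classes in $G$ or $\tl\GL_N$ with invariant $P$ are indexed by elements $c$ of a torsor under $K_0^\times/\mathrm{N}(K^\times)$, and their centralizer is $T_P$, with three provisos.
\begin{itemize}
\item For orthogonal groups, only those $c$ occur which define the given quadratic space.
\item For $\SO_{2n}$, each $c$ gives two classes, exchanged by the outer automorphism.
\item For $\tl\GL_N$ with $N$ odd there is a further invariant $d\in k^\times/k^{\times2}$, and the centralizer is $T_P\times\{\pm1\}$.
\end{itemize}

Let $k$ be local. Write $O_{P,c,d}(f)$ for the orbital integral modulo $T_P(k)$, normalized by the square root of the discriminant, and $SO_P(f)$ for the sum over $c$. Let $G'=G^+\times G^-$ be an endoscopic group and $P=P^+P^-$. The Whittaker normalized transfer factor has the form
\begin{equation}\label{Delta}
\Delta=\epsilon\cdot\mathrm{sgn}_{K^-/K_0^-}(cdR)\cdot\chi(dR').
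\end{equation}
Here $\mathrm{sgn}$ is the product of the norm residue characters of the factors of $K^-/K^-_0$. The terms $R,R'$ are explicit rational expressions in $y$, $P^\pm$ and the pinning, and $\epsilon$ is a quotient of root numbers of quadratic characters. The terms $d,\chi$ are present only for $\tl\GL_N$ with $N$ odd. In characteristic $p$ we take the formulas of \cite{W} as the definition; only the shape \eqref{Delta} will be used.

We call $f'$ a \emph{transfer} of $f$ if
\[
SO_{P^+,P^-}(f')=\kappa^{-1}\sum_{c,d}\Delta\cdot O_{P,c,d}(f),
\]
where $\kappa=\kappa_N$ in the twisted case and $\kappa=1$ otherwise.

\subsection{Main Theorem 1: local $A$-packets}
An $A$-parameter for $G$ over a local field $k$ is an $N$-dimensional representation $\psi$ of $W_k\times\SL_2(\C)\times\SL_2(\C)$, bounded on $W_k$, with the sign and determinant of $G$. Let $\mathcal S_\psi$ be the component group of its centralizer in $\widehat G$, modulo the center. Let $s_\psi$ be the image of $-1$ in the second $\SL_2(\C)$.

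The representation $\pi_\psi$ of $\GL_N(k)$ has Arthur's extension to $\tl\GL_N(k)$, normalized by a Whittaker functional on its standard module. We denote the twisted character by $\tl\Theta_\psi$. Given a packet $\Pi_\psi$ with characters $\pair{\cdot,\pi}$ of $\mathcal S_\psi$, put
\[
\Theta_\psi=\sum_{\pi\in\Pi_\psi}\pair{s_\psi,\pi}\Theta_\pi.
\]
This notation extends multiplicatively to products.

\begin{thm}\label{main1}
Let $k$ be a local field of odd characteristic. Every test function has a transfer to every endoscopic group. There is a unique system of finite sets $\Pi_\psi$ of irreducible representations, with characters $\pair{\cdot,\pi}$ of $\mathcal S_\psi$, such that each $\Theta_\psi$ is stable and
\begin{align}
\Theta_{\psi'}(f')&=\tl\Theta_\psi(f) &&\text{if } G'\in\EE(N),\tag{\textbf{ECR1}}\label{ECR1}\\
\Theta_{\psi'}(f')&=\sum_{\pi\in\Pi_\psi}\pair{ss_\psi,\pi}\Theta_\pi(f) &&\text{if } G'\in\EE(G).\tag{\textbf{ECR2}}\label{ECR2}
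\end{align}
Here $f'$ is any transfer of $f$, and $\psi'$ is any $A$-parameter of $G'$. Its image is $\psi=\psi^+\oplus\psi^-$, and $s$ acts by $\pm1$ on $\psi^\pm$.
\end{thm}

Over $p$-adic fields this is \cite[Theorem 2.2.1]{Ar}, completed by \cite{AGIKMS,HD}, together with multiplicity one \cite{Moe1}. We use it freely there.

\subsection{Main Theorem 2: the multiplicity formula}\label{sec.global}
Let $F$ be a global function field of odd characteristic. The letter $\tau$ denotes a unitary cuspidal representation of some $\GL_d(\A)$. By \cite{LLa} it is everywhere tempered and corresponds to an irreducible $\ell$-adic representation of the Weil group. This defines its sign when it is self-dual.

A \emph{class} is a formal sum $\mathbf c=\boxplus_j\tau_j|\cdot|^{x_j}$ with $x_j$ real. Every automorphic representation of a classical group has a class, by \cite{VLa,LLa} applied to its cuspidal support. The underlying semisimple representation has the sign and determinant of $G$. It gives the Satake parameters at unramified places and, by \cite{GeL}, the supercuspidal support at Iwahori-spherical places.

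A \emph{block} is a class $\tau[b]=\tau|\cdot|^{-B}\boxplus\tau|\cdot|^{-B+1}\boxplus\dots\boxplus\tau|\cdot|^{B}$, where we always write $B=(b-1)/2$. If $\tau$ is self-dual, the sign of the block is $(-1)^{b-1}$ times that of $\tau$. An \emph{$A$-parameter} is a sum of blocks. Let $\Psi_2(G)$ be the set of sums $\psi=\boxplus_{i=1}^r\tau_i[b_i]$ of distinct self-dual blocks, each having the sign of $G$, with the dimension and determinant of $G$.

For any sum of distinct self-dual blocks put
\[
\ep_{ij}=\begin{cases}\ep(\tfrac12,\tau_i\times\tau_j)^{\min(b_i,b_j)}&\text{if $b_i+b_j$ is odd},\\ 1&\text{otherwise},\end{cases}
\qquad e_\psi=\prod_{i<j}\ep_{ij}.
\]
Let $\psi\in\Psi_2(G)$. Let $A_\psi^+$ be the group of subsets $s\subset\{1,\dots,r\}$ whose blocks have even total dimension. It maps to each $\mathcal S_{\psi_v}$ and contains $s_\psi=\{i\mid b_i\text{ even}\}$. Arthur's character is
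\[
\ep_\psi(s)=\prod_{i\in s,\ j\notin s}\ep_{ij},
\]
so that $\ep_\psi(s_\psi)=e_\psi$. Let $\Pi_\psi(\ep_\psi)$ be the set of $\pi=\otimes'_v\pi_v$ with $\pi_v\in\Pi_{\psi_v}$ and $\prod_v\pair{\cdot,\pi_v}=\ep_\psi$ on $A^+_\psi$. Put $m_\psi=2$ if $o(G)=2$ and all blocks have even dimension, and $m_\psi=1$ otherwise.

\begin{thm}\label{main2}
For every classical group $G$ over $F$,
\[
L^2_\disc(G(F)\bs G(\A))\cong
\bigoplus_{\psi\in\Psi_2(G)}\ \bigoplus_{\pi\in\Pi_\psi(\ep_\psi)}\pi^{\oplus m_\psi}
\]
as modules over the algebra of test functions.
\end{thm}

\section{Close local fields}\label{sec.close}
In this section $k=\F_q((t))$ with $q$ odd. We construct the packets, and prove the character relations for a particular choice of transfers.

\subsection{Families of fields}
Let $k_m$ be obtained by adjoining $p^{1/m}$ to the unramified extension of $\mathbb Q_p$ with residue field $\F_q$, and put $k_\infty=k$. Expansions with Teichm\"uller digits identify $\bigsqcup_{m\le\infty}k_m$ with $(\mathbb N\cup\{\infty\})\times k$. The field operations are continuous for this topology, since the integers of $k_m$ modulo $p$ are $\F_q[t]/t^m$. (Such families appear in \cite{LH}.) Our groups, pinnings, quadratic characters and additive character extend to the family. By Hensel's lemma, integration along the fibers of a smooth morphism preserves locally constant compactly supported functions on such families.

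For a congruence subgroup $\mathcal K$ and all large $m$, Kazhdan \cite{Ka} and Ganapathy \cite{Ga2} construct an isomorphism $f\mapsto f_m$ of Hecke algebras of level $\mathcal K$. It matches corresponding double cosets, so the $f_m$ and $f_\infty=f$ form a locally constant function on the family. It respects pinned automorphisms, the involution and the value at $1$.

In bounded depth it therefore gives a bijection $\pi\mapsto\pi_m$ of irreducible representations which preserves temperedness and formal degrees. For $\GL_N$ this bijection agrees with Deligne's bijection on parameters \cite{Ga1,ABPS}, so it preserves signs.

\begin{lem}\label{limit}
If $f'_m$ is a transfer of $f_m$ for infinitely many $m$, then $f'$ is a transfer of $f$.
\end{lem}
\begin{proof}
The map from regular elements to regular polynomials is smooth. With the canonical measures on the tori $T_P$, sums of orbital integrals are integrals along its fibers, up to a locally constant factor.

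The sign $\mathrm{sgn}_{K/K_0}(a)$ is the quotient of the Hasse invariants of the quadratic forms $\tr(az\bar z)$ and $\tr(z\bar z)$. Since $p$ is odd, the isometry class of a non-degenerate form is locally constant on the family, and hence so is $\Delta$. Thus both sides of the transfer identity are locally constant in $(m,P^+,P^-)$.
\end{proof}

\begin{lem}\label{transport}
In bounded depth and for large $m$, the map $\pi\mapsto\pi_m$ commutes with ordinary and twisted parabolic induction in the Grothendieck group, and with Arthur's extension.
\end{lem}
\begin{proof}
The constant term of $f$ is a fiber integral, so it commutes with $f\mapsto f_m$ for large $m$. The Hecke algebra is finitely generated and the modules concerned have bounded dimension. Hence finitely many $f$ determine their classes, which gives the first assertion.

For the second, parabolic induction reduces us to finitely many tempered self-dual $\pi$. If $u\in\pi^{\mathcal K}$, the Whittaker functional kills $\theta u-u$. So this vector is killed by integration against the generic character over some compact unipotent subgroup. That identity persists in $\pi_m$. The conductor of $\pi_m$ is bounded in terms of its depth, so by the essential vector \cite{JPSS} its Whittaker functional is nonzero on $\pi_m^{\mathcal K}$ for some $\mathcal K$ independent of $m$. Hence the transported $\theta$ fixes this functional.
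\end{proof}

\subsection{Uniform bounds for depth}
The \emph{infinitesimal parameter} of an $L$-parameter is the semisimple representation of the Weil group underlying it. Over $p$-adic fields it is compatible with parabolic induction (see \cite{X}).

\begin{lem}\label{depth}
For every $r$ there is $r'$, independent of $m<\infty$, with the following property. If an irreducible representation $\pi$ of $G(k_m)$ or its parameter $\phi$ has depth at most $r$, then both have depth at most $r'$.
\end{lem}
\begin{proof}
The correspondences for general linear groups and for $\SO_2$ preserve depth. So we may assume that $G$ is semisimple and $\pi$ is supercuspidal.

By \cite{ILM,BP}, the formal degree $d(\pi)$ is $|\gamma(0,\mathrm{Ad}\circ\phi)|$ divided by the order of the centralizer of $\phi$. That order and the $L$-factors involved take finitely many values. Hence
\[
2\log_q d(\pi)=\mathrm{Sw}(\mathrm{Ad}\circ\phi)+O(1).
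\]
The center of $\widehat G$ is a $2$-group, so $\phi$ and $\mathrm{Ad}\circ\phi$ have the same depth. Thus $\phi$ has bounded depth if and only if $d(\pi)$ is bounded.

If $\pi$ has bounded depth, then $d(\pi)$ is bounded, because $G(k)$ has finitely many supercuspidal representations of that depth.

Conversely, by \cite{St}, $\pi$ is compactly induced from a representation $\rho$ of the stabilizer of a point $x$ of the building, taken from a fixed finite set. A bound on $d(\pi)$ gives a bound $D$ on $\dim\rho$. The restriction of $\rho$ to the pro-$p$ group $G_{x,0+}$ is monomial, so $\rho$ kills the $D$-th derived subgroup of $G_{x,0+}$.

The closed derived subgroup of $G_{x,u}$ contains $G_{x,u'}$, with $u'$ depending only on $u$. Indeed, as $p$ is odd, commutators with the torus give filtration subgroups of the root groups, and opposite root groups generate a filtration subgroup of the torus. So $\rho$, and therefore $\pi$, has bounded depth.
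\end{proof}

\subsection{Packets and transfers}
Transport the $L$-parameters, $A$-packets and pairings from $k_m$ to $k$. In bounded depth they are determined, through parabolic induction, by those of finitely many parameters of good parity. By Lemma \ref{depth} there are finitely many possibilities for these.

By a diagonal argument, we pass to a subsequence of the $k_m$ along which all these data are eventually constant in each depth. This defines them over $k$. For an $L$-parameter $\phi$, let $S_\phi$ be the sum of the characters of the standard modules of the members of $\Pi_\phi$. Call $f'$ a \emph{good transfer} of $f$ if $f'_m$ is a transfer of $f_m$ for all large $m$. By Lemma \ref{limit} it is a transfer.

\begin{prop}\label{local}
\begin{enumerate}
\item Every $f$ has a good transfer. For good transfers, \eqref{ECR1} and \eqref{ECR2} hold, and in the twisted case $S_\phi(f')$ is the twisted standard character of $\phi$ evaluated at $f$.
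\item In the unramified situation, the Satake transform gives a good transfer of a spherical function, and its transfer to a ramified endoscopic group is $0$. An unramified $A$-packet has exactly one spherical member, whose character is trivial.
\item The members of $\Pi_\psi$ have the infinitesimal parameter of $\psi$. Their Langlands exponents are bounded in absolute value by the largest exponent of $\pi_\psi$.
\item Let $A$ be a formal combination of irreducible characters, with finitely many terms in bounded depth. If $A$ kills all functions with vanishing stable orbital integrals, then it is a combination of the $S_\phi$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{depth} there is $r$ such that, for all large $m$, the function $f_m$ kills the representations whose parameter has depth greater than $r$. The representations of $G'(k_m)$ whose parameter has depth at most $r$ fill finitely many Bernstein components. They have fixed vectors under a congruence subgroup $\mathcal K'$ independent of $m$.

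Fix a large $m_1$. Take a transfer of $f_{m_1}$ and project it to these components; this does not change its stable traces. Modulo commutators the result is bi-invariant under $\mathcal K'$, so it is $f'_{m_1}$ for some $f'$ on $G'(k)$.

By the choice of the subsequence and Lemma \ref{transport}, the pair $(f_m,f'_m)$ satisfies the tempered character relations for all $m\ge m_1$. Over $k_m$ the stable tempered traces determine the stable orbital integrals. So $f'$ is a good transfer. The character relations for any good transfer are inherited from $k_m$.

(2) The first assertion follows from the fundamental lemma over $k_m$ \cite{Ha,LMW}. Applying the character relations to the unit elements gives $\sum_\pi\pair{ss_\psi,\pi}\dim\pi^{G(\mathfrak o)}=1$ for every $s$. This implies the second.

(3) Over $k_m$, the members of $\Pi_\psi$ are constituents of standard modules with parameters $\phi^+\oplus\phi^-$, where $\pi_{\phi^\pm}$ occurs in the standard module of $\pi_{\psi^\pm}$; see \cite[\S2.2]{Ar}. Both assertions follow.

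(4) If $S_\phi(f)=0$ for all $\phi$, then $f_m$ has vanishing stable orbital integrals for large $m$, and so does $f$. The set of such $f$ is preserved by projection to the parameters of bounded depth. Hence each such truncation of $A$ becomes a stable virtual character over $k_m$, where the assertion is known (\cite{Ar}, \cite[Chapter XI]{MW3}).
\end{proof}

Until Section \ref{sec.stab}, all transfers are good transfers.

\section{The regular trace formula}\label{sec.TF}
Let $S$ be a finite set of places of $F$, outside which the pinnings and the additive character are unramified. Fix a self-dual class $\mathbf c$ of dimension $N$, unramified outside $S$. The letter $H$ denotes a product of classical groups, unramified outside $S$, obtained from a member of $\EE(N)$ by repeatedly passing to endoscopic groups of the factors. Automorphic representations of $H$ have classes of dimension $N$.

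\subsection{Test functions}
Choose $w\notin S$ such that all quadratic characters unramified outside $S$ are trivial at $w$, and such that $-1$ is not an eigenvalue of $\mathbf c_w$. This is possible by Chebotarev's theorem. Indeed, for an odd prime $\ell$, take $w$ whose Frobenius is residually trivial on every $\ell$-adically integral constituent of $\mathbf c$. The eigenvalues of the other constituents are not $\ell$-adic units.

Put $\lambda=(2^n,\dots,4,2)$. No non-empty signed sum of its entries vanishes. Let $\mu\in\Z^N$ be the decreasing vector with entries $\pm\lambda_i/2$, and $0$ if $N$ is odd. Let $I$ be an Iwahori subgroup at $w$. For $l\ge1$ we define test functions $f_l$.
\begin{itemize}
\item On $H(F_w)$, it is the sum of the Bernstein elements $\theta_{l\lambda'}$, over the $H$-dominant signed permutations $\lambda'$ of $\lambda$.
\item On $\tl\GL_N(F_w)$, it is $\theta_{l\mu}\rtimes\theta$.
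\end{itemize}
Here $\theta_\nu$ is the normalized characteristic function of $I\nu(\varpi_w)I$. For regular $\nu$, every element of its support is (twisted) $I$-conjugate to an element of $\nu(\varpi_w)T(\mathfrak o_w)$, where $T$ is the diagonal torus; see \cite{Lab}.

Hence $\kappa^{-1}\sum_{c,d}O_{P,c,d}(f_l)$ is $1$ if $P$ splits with roots of valuations $\pm l\lambda_i$, and is $0$ otherwise. The transfer factors are trivial on these classes, so the functions $f_l$ are transfers of one another. The transfer to a datum ramified at $w$ is zero. The same holds over $p$-adic fields, so these transfers are good.

Write the eigenvalues of $\mathbf c_w$ as $\alpha_i^{\pm1}$ for $1\le i\le n$, together with $1$ if $N$ is odd. Put
\[
\Phi(l)=\sum_{\lambda'}\prod_i\alpha_i^{l\lambda'_i},\qquad Q=\max_{\lambda'}\prod_i|\alpha_i|^{\lambda'_i},
\]
where $\lambda'$ runs over all signed permutations of $\lambda$. This is the trace of $f_l$ on a principal series of $H(F_w)$ with parameter $\mathbf c_w$. It is an exponential sum with positive coefficients, so it is not $o(Q^l)$.

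\begin{lem}\label{leading}
Let $\pi_w$ be a constituent of this principal series. Then $\tr\pi_w(f_l)$ is $\Phi(l)+o(Q^l)$ if $\pi_w$ is spherical, and $o(Q^l)$ otherwise.
\end{lem}
\begin{proof}
The trace is a sum over the exponents of the Jacquet module of $\pi_w$. Since $\lambda$ is regular, only exponents with antidominant real part can give terms of size $Q^l$.

Let $L$ be the Levi subgroup centralizing that real part. The relevant unitary principal series of $L$ is irreducible by \cite{Ke}, because $-1$ is not an eigenvalue. By the Langlands classification, all the exponents in question belong to the Langlands quotient. This quotient is the spherical constituent.
\end{proof}

Our global test functions are $f=f_S\otimes h\otimes f_l$. Here $h$ lies in the spherical Hecke algebra of $\GL_N$ outside $S\cup\{w\}$, and is transferred to $H$ by the Satake transform. We fix $f_S$ and $h$, and let $l\to\infty$.

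\subsection{The geometric side}
Let $J^H(f)$ and $\tl J(f)$ be the values of the trace formulas of \cite{LL} for $H$ and $\tl\GL_N$. For a classical group $G$ put
\[
T^G(f)=\sum_{P}2^{-i(P)}\vol(T_P(F)\bs T_P(\A))\prod_vSO_P(f_v).
\]
The sum is over the elliptic regular polynomials, and $i(P)$ is the number of irreducible factors of $P$. It is a finite sum. We extend $T$ multiplicatively to products.

\begin{prop}\label{geom}
For large $l$ we have
\[
J^G(f)=o(G)\sum_{G'\in\EE(G)}T^{G'}(f'),\qquad
\kappa_N\tl J(f)=\sum_{G'\in\EE(N)}T^{G'}(f').
\]
\end{prop}
\begin{proof}
Let $P\in F[y]$ be the invariant of an element in the support of $f$. It is regular, since its roots at $w$ have distinct nonzero valuations.

If $P$ were not elliptic, it would have a monic factor $P_1$ coprime to its own reciprocal. Then $P_1(0)\in F^\times$ has valuation of absolute value at least $l$ at $w$. Its valuations at the other places are bounded independently of $l$, and vanish outside a fixed finite set. This contradicts the product formula for large $l$.

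Hence the kernels attached to proper (twisted) parabolic subgroups vanish on the diagonal. The trace formula is independent of the truncation parameter, and is the sum of the regular elliptic orbital integrals, weighted by the volumes of their centralizers.

Fix an elliptic $P$, so that $K=\prod_iK_i$ is a product of $i(P)$ fields. By class field theory and the Hasse--Minkowski theorem, an adelic invariant $(c_v)$ is rational exactly when $\prod_v\mathrm{sgn}_{K_i/K_{i,0}}(c_vR)=1$ for all $i$. It then comes from a unique rational $c$. The characteristic function of this condition is
\[
2^{-i(P)}\sum_{P=P^+P^-}\prod_v\Delta_v.
\]
Here we use \eqref{Delta} and the triviality of the global root number of a quadratic character. Summing over $(c_v)$ gives the first formula, since each $c$ gives $o(G)$ conjugacy classes. It also gives the second for even $N$.

For odd $N$, the disconnected centralizer contributes a factor $1/2$. We apply Poisson summation in $d$ to $F^\times/F^{\times2}\subset\A^\times/\A^{\times2}$. This subgroup is its own annihilator for the Hilbert symbol, and the self-dual measure gives each point of $F_v^\times/F_v^{\times2}$ mass $1/2$. We obtain the sum over $\chi$ and the local factors $\kappa^{-1}$.
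\end{proof}

\subsection{The spectral side}
We use the fine spectral expansion of \cite[Chapter 14]{LL}, with its terms grouped by isomorphism classes of representations. At a given level it is a finite sum of terms
\begin{equation}\label{spec}
\int_{\XX}\tr\bigl(\mathcal M(\sigma)I(\sigma,f)\bigr)\,d\sigma.
\end{equation}
Here $\sigma$ is a unitary discrete automorphic representation of a Levi subgroup $M$. The set $\XX$ is an orbit of the compact torus of unitary unramified characters of a (twisted) Levi subgroup $L\supset M$. The operator $\mathcal M(\sigma)$ is continuous in $\sigma$ and independent of $f$. The terms in which $L$ is the whole group form the discrete part
\begin{equation}\label{disc}
\sum_M|W(M)|^{-1}\sum_{u}|\det(u-1\mid\mathfrak a_M)|^{-1}\sum_{\sigma\cong u\sigma}\tr\bigl(M(u)I(\sigma,f)\bigr),
\end{equation}
where $u$ runs over the regular (twisted) Weyl elements.

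Call $\mathbf c$ \emph{isolated} if it is not of the form $\psi_1\boxplus\psi_0\boxplus\psi_1^\vee$, with $A$-parameters $\psi_0$ and $\psi_1\ne0$. An isolated class is either not an $A$-parameter, or a sum $\psi$ of $r$ distinct self-dual blocks.

In the second case let $\sigma$ be the product of the corresponding Speh representations. It is fixed by a unique twisted Weyl element $u$, which acts by $-1$ on $\mathfrak a_M$. The induced representation is irreducible. So its global twisted operator is a scalar $e'_\psi$ times the product of the local Arthur extensions.

Let $I^H_{\mathbf c}(f_S)$ be the trace of $f_S$ on the vectors of $L^2_\disc(H(F)\bs H(\A))$ which have class $\mathbf c$ and are spherical outside $S$.

\begin{prop}\label{asymp}
Assume that $\mathbf c$ is isolated, and that for classical groups with smaller $N$ the classes of all discrete automorphic representations are $A$-parameters. Given $f_S$, there is $h_0$ with $\widehat h_0(\mathbf c)=1$ such that, for every multiple $h$ of $h_0$ with $\widehat h(\mathbf c)=1$,
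\[
J^H(f)=I^H_{\mathbf c}(f_S)\Phi(l)+o(Q^l),\qquad
\tl J(f)=\tl I_{\mathbf c}(f_S)\Phi(l)+o(Q^l).
\]
Here $\tl I_\psi=2^{-r}e'_\psi\prod_{v\in S}\tl\Theta_{\psi_v}$, and $\tl I_{\mathbf c}=0$ if $\mathbf c$ is not an $A$-parameter.
\end{prop}
\begin{proof}
The level is independent of $h$ and $l$, so finitely many $\XX$ occur. On the complexification of $\XX$, the Satake parameter at any one place is a finite morphism. So if no point of the complexification has class $\mathbf c$, some $h$ with $\widehat h(\mathbf c)=1$ vanishes on $\XX$. Let $h_0$ be the product of these. It remains to treat the orbits whose complexification contains a point of class $\mathbf c$.

Suppose that this point is not unitary. Let $\nu,\nu_\sigma\in\mathbb R^N$ be the vectors of real exponents of $\mathbf c$ and of $\sigma\in\XX$. After a permutation, $\nu=\nu_\sigma+a$ with $a\ne0$ constant on each block of $M$. On each block $\nu_\sigma$ is symmetric about $0$, and $\nu$ is symmetric about $0$. Hence $\nu_\sigma-a$ is also a permutation of $\nu$.

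Thus $\nu_\sigma$ is the midpoint of two distinct permutations of $\nu$. As $\mu$ is regular,
\[
\max_{g\in\mathfrak S_N}\pair{g\nu_\sigma,\mu}<\max_{g\in\mathfrak S_N}\pair{g\nu,\mu}=\log_{q_w}Q.
\]
The constituents of the class of $\sigma$ are unramified twists of those of $\mathbf c$. So they are unramified and essentially tempered at $w$. It follows that the eigenvalues of $\theta_{\lambda'}$ or $\theta_\mu$ on $I(\sigma_w)^I$ are bounded by some $Q'<Q$. The $l$-th powers of these operators are $O(l^CQ'^l)$ for some $C$, uniformly on $\XX$. So \eqref{spec} is $o(Q^l)$.

Suppose now that the point is unitary. Since $\mathbf c$ is isolated, for $H$ we must have $M=H$, and Lemma \ref{leading} gives the first formula. For $\tl\GL_N$ we must be in the discrete part, with $\mathbf c=\psi$. The $|W(M)|$ orderings of the blocks contribute $2^{-r}e'_\psi\prod_v\tl\Theta_{\psi_v}(f_v)$ to \eqref{disc}. Finally $\tl\Theta_{\psi_w}(f_l)=\Phi(l)+o(Q^l)$ by Proposition \ref{local} and Lemma \ref{leading}.
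\end{proof}

\subsection{The comparison}
The group $G$ itself occurs in the first formula of Proposition \ref{geom} with total coefficient $\iota_G=2,1,4$ in the three cases. Solving recursively, we can write $T^H(f)=\sum_{H'}a_{H'}J^{H'}(f^{H'})$ for large $l$. Here $H'$ runs over chains of endoscopic groups, and the constants $a_{H'}$ are multiplicative in products. Define
\[
T^H_{\mathbf c}(f_S)=\sum_{H'}a_{H'}I^{H'}_{\mathbf c}(f_S^{H'}).
\]
Like $I_{\mathbf c}$, it satisfies
\begin{equation}\label{product}
T^{G^+\times G^-}_{\mathbf c}=\sum_{\mathbf c=\mathbf c^+\boxplus\mathbf c^-}T^{G^+}_{\mathbf c^+}\otimes T^{G^-}_{\mathbf c^-}.
\end{equation}
Here and below, the classes for a symplectic factor include its quadratic twist.

\begin{cor}\label{compare}
Under the hypotheses of Proposition \ref{asymp}, $T^H_{\mathbf c}(f_S)$ depends only on the stable orbital integrals of $f_S$, and
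\[
I^G_{\mathbf c}(f_S)=o(G)\sum_{G'\in\EE(G)}T^{G'}_{\mathbf c}(f'_S),\qquad
\kappa_N\tl I_{\mathbf c}(f_S)=\sum_{G'\in\EE(N)}T^{G'}_{\mathbf c}(f'_S).
\]
\end{cor}
\begin{proof}
One function $h$ serves for the finitely many groups and functions involved. For it, $T^H(f)=T^H_{\mathbf c}(f_S)\Phi(l)+o(Q^l)$. Since $\Phi(l)$ is not $o(Q^l)$, the assertions follow from the definition of $T^H$ and Proposition \ref{geom}.
\end{proof}

\section{Parameters of the discrete spectrum}\label{sec.param}

\subsection{A positivity argument}
The next lemma is a simple form of \cite[Proposition 3.5.1]{Ar}. By a parameter we mean here a family $\phi=(\phi_v)_{v\in S}$ of $L$-parameters. Call a set $\PP$ of parameters \emph{saturated} if $\phi'\in\PP$ whenever $S_{\phi'}$ contains a member of $\Pi_\phi$ with $\phi\in\PP$.

\begin{lem}\label{positive}
For each simple $G\in\EE(N)$ let $A_G=\sum_\phi a_{G,\phi}S_\phi$, with finitely many terms in bounded depth. Assume that $\sum_GA_G(f'_S)=0$ for all test functions $f_S$ on $\tl\GL_N$.
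\begin{enumerate}
\item We have $\sum_Ga_{G,\phi}=0$ for every $\phi$.
\item Let $\PP$ be saturated. Suppose that every irreducible character with parameter in $\PP$ has a non-negative coefficient in every $A_G$. Then $a_{G,\phi}=0$ for all $G$ and all $\phi\in\PP$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the linear independence of twisted standard characters.

For (2), fix an infinitesimal parameter; finitely many $\phi$ have it. Among those in $\PP$ with some $a_{G,\phi}\ne0$, take one whose Langlands exponents have maximal norm. Then $a_{G,\phi}$ is the coefficient in $A_G$ of each member of $\Pi_\phi$. So it is non-negative for every $G$, contradicting (1).
\end{proof}

\begin{prop}\label{arthur}
The class of a discrete automorphic representation of a classical group is an $A$-parameter.
\end{prop}
\begin{proof}
Use induction on $N$, and let $\mathbf c$ be a class which is not an $A$-parameter. Then $I^H_{\mathbf c}=0$, and hence $T^H_{\mathbf c}=0$, unless $H$ is simple. For simple $G$, Corollary \ref{compare} gives $I^G_{\mathbf c}=\iota_GT^G_{\mathbf c}$ and $\sum_GT^G_{\mathbf c}(f'_S)=0$. By Proposition \ref{local}(4) and Lemma \ref{positive}, with $\PP$ the set of all parameters, $I^G_{\mathbf c}=0$.
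\end{proof}

\subsection{Exponents of automorphic forms}
A \emph{word} of an automorphic form is a sequence $(\tau_1|\cdot|^{x_1},\dots,\tau_t|\cdot|^{x_t})$ which is the linear part of a cuspidal component of its constant term along the stabilizer of an isotropic flag. We allow all isotropic flags, so that both classes of Siegel parabolic subgroups of a split $\SO_{2n}$ are included.

A \emph{head} is a non-empty initial part of a word. Its \emph{mean} is the average of the $x_j$, weighted by the ranks of the $\tau_j$. By Langlands' criterion \cite[I.4.11]{MW2}, a form is square-integrable if and only if all its heads have negative mean. A \emph{segment} is a sequence $\tau[u,v]=(\tau|\cdot|^u,\tau|\cdot|^{u+1},\dots,\tau|\cdot|^v)$.

\begin{lem}\label{words}
\begin{enumerate}
\item An automorphic form which is not square-integrable has a head which is a segment of non-negative mean.
\item The letters of any head of a discrete representation $\pi$ can be partitioned into segments of negative mean.
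\item If a word of $\pi$ begins with $\tau|\cdot|^{-x}$, then $\tau[2x+1]$ is a block of its parameter.
\end{enumerate}
\end{lem}
\begin{proof}
Take a shortest head of maximal mean. The corresponding component of the constant term satisfies Langlands' criterion on its linear factor, modulo the center. So the head is a segment by \cite{MW1}. This proves (1).

For (2), a head defines a nonzero automorphic form on a general linear group. Apply the same choice to this form repeatedly. We obtain segments of non-increasing means. The first is a head of $\pi$, so all the means are negative.

For (3), note that $x>0$. Apply (1) repeatedly to the form which remains after the first letter. We obtain a head $(\tau|\cdot|^{-x},\Delta_1,\dots,\Delta_t)$ of $\pi$, in which the $\Delta_i$ are segments of non-negative mean, followed by a discrete representation $\pi_0$. Let $n_\tau(y)$, $m_\tau(y)$ and $m^0_\tau(y)$ be the multiplicities of $\tau|\cdot|^y$ in this head and in the classes of $\pi$ and $\pi_0$. Then
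\[
m_\tau(y)=m^0_\tau(y)+n_\tau(y)+n_{\tau^\vee}(-y).
\]
We must show that $m_\tau(-x)>m_\tau(-x-1)$. We compare the three terms.
\begin{itemize}
\item $m^0_\tau(-x)\ge m^0_\tau(-x-1)$, by Proposition \ref{arthur}.
\item $n_\tau(-x)>n_\tau(-x-1)$, since a $\Delta_i$ containing $-x-1$ contains $-x$.
\item $n_{\tau^\vee}(x)\ge n_{\tau^\vee}(x+1)$. Otherwise some $\Delta_i$ begins with $\tau^\vee|\cdot|^{x+1}$. Then $n_{\tau^\vee}(x+1)>n_{\tau^\vee}(-x-1)$, contradicting (2).\qedhere
\end{itemize}
\end{proof}

We will use the following consequence of (2).
\begin{itemize}
\item[$(\ast)$] If a head of $\pi$ consists of some of the letters of a segment of non-negative mean, then it does not contain the last letter of that segment.
\end{itemize}

\subsection{Lengthening a block}
Let $E(s,\tau\otimes\pi)$ denote the Eisenstein series induced from $\tau|\cdot|^s\otimes\pi$, and $M(s,\tau\otimes\pi)$ its intertwining operator. We use the meromorphic continuation and the constant term formula for arbitrary automorphic inducing data \cite{BL}. In particular, the words of $E(s,\tau\otimes\pi)$ are obtained from those of $\pi$ by inserting $\tau|\cdot|^s$ or $\tau^\vee|\cdot|^{-s}$.

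Let $\pi$ have parameter $\psi=\boxplus_j\tau_j[b_j]$. On vectors spherical outside a large set $S$, the operator $M(s,\tau\otimes\pi)$ is the product of the local operators at $S$ and of
\begin{equation}\label{GK}
\frac{L^S(2s,\tau,R)}{L^S(2s+1,\tau,R)}\prod_j\frac{L^S(s-B_j,\tau\times\tau_j^\vee)}{L^S(s+B_j+1,\tau\times\tau_j^\vee)}.
\end{equation}
From now on $R=\mathrm{Sym}^2$ for $\SO_{2n+1}$, and $R=\wedge^2$ otherwise. The unnormalized local operators have no zeros, as one sees from functions supported on the open cell.

Let $D$ be the largest rank of the $\tau_j$. Call a block $\tau[b]$ of $\psi$ \emph{exposed} if no $b_j$ lies in the interval $(b,b+2D+2]$.

\begin{lem}\label{raise}
Let $\pi$ be discrete, and let $\tau[b]$ be an exposed block of $\psi$. Then $\tau$ is self-dual and $\tau[b]$ occurs once in $\psi$. The series $E(s,\tau\otimes\pi)$ has a simple pole at $s_0=B+1$. Its residue is square-integrable, with parameter obtained from $\psi$ by replacing $\tau[b]$ with $\tau[b+2]$.
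\end{lem}
\begin{proof}
Let $m$ be the multiplicity of $\tau[b]$. At $s_0$, every argument in \eqref{GK} is at least $1$ or less than $-D$. The completed $L$-functions do not vanish there, and the tempered local factors have no poles there. So \eqref{GK} has a pole of order $m$.

By Lemma \ref{words}(3), no word of $\pi$ begins with a letter of exponent $-s_0$. Hence $M(s,\tau\otimes\pi)$ is the only part of the constant term whose first letter specializes to $\tau^\vee|\cdot|^{-s_0}$. So the Eisenstein series has a pole of order at least $m$.

We claim that all its polar Laurent coefficients are square-integrable. If not, one of them has a head which is a segment of non-negative mean. By $(\ast)$ the last letter is the inserted one, so the head is $\tau[u,s_0]$ with $u\ge-s_0$. The case $u=s_0$ arises only from the inducing section, which is holomorphic. Otherwise $\tau[u,s_0-1]$ is a head of $\pi$. It has negative mean, so $u=-s_0$, which was just excluded.

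Hecke operators act semisimply on square-integrable automorphic forms. Their eigenvalues on $E(s,\tau\otimes\pi)$ do not all have zero derivative at $s_0>0$. A pole of order at least $2$ would produce a Jordan block among the polar coefficients. So the pole is simple and $m=1$.

The residue has class $\psi\boxplus\tau|\cdot|^{s_0}\boxplus\tau^\vee|\cdot|^{-s_0}$. By Proposition \ref{arthur} this is an $A$-parameter, which forces $\tau\cong\tau^\vee$.
\end{proof}

\begin{prop}\label{free}
The parameter of a discrete automorphic representation is a sum of distinct self-dual blocks.
\end{prop}
\begin{proof}
List the blocks by decreasing $b$. The first is exposed, and by Lemma \ref{raise} it can be lengthened indefinitely. Once it is long enough, the second is exposed and can be lengthened any prescribed number of times. Continuing, we can expose any given block without changing its multiplicity. Lemma \ref{raise} then applies to it.
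\end{proof}

\begin{lem}\label{vanish}
Let $\pi$ be discrete, and let $\tau[b]$ be a block of its parameter with $b$ maximal. Let $U$ be the Speh representation with class $\tau[b]$. Then $E(y,U\otimes\pi)$ vanishes at $y=0$, and $M(0,U\otimes\pi)=-1$.
\end{lem}
\begin{proof}
The words of $E(0,U\otimes\pi)$ are shuffles of a word of $\pi$ with two initial parts of $\tau[-B,B]$. All their exponents lie in $[-B,B]$. By $(\ast)$, the only head which is a segment of non-negative mean is $\tau[-B,B]$. The corresponding component of the constant term is $(1+M(0))f$, where $f$ is the inducing section. So the second assertion follows from the first.

Suppose that the first fails. The values at $y=0$ then contain an irreducible representation $\pi'$, in whose parameter $\tau[b]$ occurs three times. As in Lemma \ref{raise}, $E(s,\tau\otimes\pi')$ has a pole of order at least $3$ at $s_0=B+1$.

By $(\ast)$, its heads at $s_0$ which are segments of non-negative mean are
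\[
\tau[s_0,s_0],\qquad \tau[-B,B],\qquad \tau[-B,s_0].
\]
The first comes from the holomorphic inducing section. The other two belong to the component of the constant term with linear part $U$. This component is obtained by applying first the operator $\tau|\cdot|^s\times U\to U\times\tau|\cdot|^s$, and then $E(s,\tau\otimes\pi)$. The operator has a simple pole at $s_0$, since its local integrals converge. The series has a simple pole by Lemma \ref{raise}.

So none of these heads occurs in the leading Laurent coefficient, which is therefore square-integrable. Its parameter contains $\tau[b]$ twice. This contradicts Proposition \ref{free}.
\end{proof}

\section{Two intertwining relations}\label{sec.sign}

\subsection{A functional on induced representations}\label{sec.Omega}
Work over a local field, with a split group. Let $I_y$ be induced from generic tempered data, twisted by a fixed real exponent and by a small complex parameter $y$. Let $A(y)$ be the standard intertwining operator for the shortest Weyl element making the real exponent antidominant. It is given by a convergent integral.

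The target of $A(y)$ is induced from the Levi subgroup $L$ centralizing the antidominant exponent. Let $\Omega_y$ be the composite of $A(y)$, evaluation at $1$, and the Jacquet integral on $L$. It is holomorphic in $y$, and $\Omega_0\ne0$ by the geometric lemma.

A \emph{costandard module} is induced like a standard module, but with antidominant exponent. Its socle is the Langlands constituent, and this socle carries the whole antidominant part of its Jacquet module.

Suppose that $I_0$ is induced from costandard modules. Then $\Omega_0$ is nonzero on the representation induced from their socles. Indeed, $\Omega_0$ factors through the antidominant part of the Jacquet module of $I_0$, and by the geometric lemma this part comes entirely from the socles.

\subsection{The twisted general linear group}
The next proposition is a global counterpart of the twisted local intertwining relation of \cite{AGIKMS}.

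\begin{prop}\label{sign}
For a sum $\psi$ of distinct self-dual blocks, $e'_\psi=e_\psi$.
\end{prop}
\begin{proof}
Embed each Speh representation in $\tau_i|\cdot|^{-B_i}\times\dots\times\tau_i|\cdot|^{B_i}$ by its constant term. Twisting the $i$-th by $|\cdot|^{y_i}$, we obtain local functionals $\Omega_{v,y}$ as above.

On $\pi_{\psi_v}$, the operator $A(0)$ is an embedding into the costandard module. With their Whittaker normalizations, the standard and costandard modules have the same twisted character, and $\pi_{\psi_v}$ occurs once in them. So they induce the same extension of $\pi_{\psi_v}$. Hence Arthur's extension fixes $\Omega_{v,0}$.

Let $E(f,y)$ be the Eisenstein series induced from $\sigma$, with $f$ spherical outside $S$. Take its constant term along the standard parabolic subgroup with Levi subgroup $L$. Project to the part whose real exponent is antidominant at $y=0$, and take the Whittaker coefficient on $L$. The formulas of Gindikin--Karpelevich and Casselman--Shalika give $C(y)\Omega_y(f)$, where $\Omega_y=\otimes_{v\in S}\Omega_{v,y}$ and
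\[
C(y)=\prod_{i<j}\ \prod_{x>x'}\frac{L^S(x-x'+y_i-y_j,\tau_i\times\tau_j)}{L^S(1+x-x'+y_i-y_j,\tau_i\times\tau_j)}\ \prod_{x=x'}\frac1{L^S(1+y_i-y_j,\tau_i\times\tau_j)}.
\]
Here $x$ and $x'$ run over the exponents of the $i$-th and $j$-th blocks.

This coefficient is invariant under $\theta$. Moreover $E(f,y)\circ\theta=E(\tl M(y)f,-y)$, where $\tl M(0)$ is the twisted operator in \eqref{disc}. Hence
\[
C(y)\Omega_y=C(-y)\,\Omega_{-y}\circ\tl M(y).
\]
Restricting to a generic line through $0$, we get $e'_\psi=(-1)^{\ord_0C}$.

If $b_i+b_j$ is odd, there are $\min(b_i,b_j)$ pairs with $x-x'=1/2$. They contribute $\ep_{ij}$. If $b_i+b_j$ is even, there is a contribution only when $\tau_i\cong\tau_j$, and then $b_i\ne b_j$. In that case the $\min(b_i,b_j)$ poles with $x-x'=1$ cancel the $\min(b_i,b_j)$ zeros with $x=x'$.
\end{proof}

\subsection{Parameters of the wrong parity}

\begin{prop}\label{parity}
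Let $N$ be even and $G$ the split group $\SO_N$ or $\SO_{N+1}$. Let $\psi$ be a sum of distinct self-dual blocks, all of sign opposite to that of $G$. Let $\tau[b]$ be a block with $b$ maximal. There is no discrete representation $\pi$ with parameter $\psi$, unramified outside $S$, such that for every $v\in S$:
\begin{enumerate}
\item the $L$-parameter of $\pi_v$ has the form $\phi_v=X_v\oplus X_v^\vee$;
\item $\phi_v$ has the infinitesimal parameter of $\psi_v$, and its exponents lie in $[-B,B]$;
\item the standard module of $\pi_v$ is generic.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\pi$ exists, and let $U$ be as in Lemma \ref{vanish}. We construct a nonzero functional fixed by $M(0,U\otimes\pi)$, which contradicts that lemma.

\emph{Step 1: the local sign.} For $v\in S$, embed $U_v$ and $\pi_v$ in their costandard modules, and let $I_y$ be induced from these, with the first twisted by $|\cdot|^y$. Section \ref{sec.Omega} gives a functional $\Omega_{v,y}$, and $\Omega_{v,0}$ is nonzero on the representation induced from $U_v\otimes\pi_v$. Put
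\[
\mathcal L_v(y)=L(1+y,U_v\otimes\phi_v)\,L(1+2y,U_v,R).
\]
By (1), $I_y$ is a summand of a representation induced from general linear groups. Its local coefficients are therefore products of Rankin--Selberg, symmetric square and exterior square $\gamma$-factors. These equal the Galois $\gamma$-factors \cite{HL1,HL2}.

Let a superscript $W$ indicate that an operator is multiplied by its local coefficient, so that it preserves Jacquet integrals. Such operators are multiplicative. Hence
\[
A^W(-y)\circ M_v^W(y)=M_L^W(y)\circ A^W(y),
\]
where $M_L^W(y)$ is induced from $L$ and preserves the Jacquet integral on $L$.

The operator $A(y)$ inverts exactly the roots in the unipotent radical for $U\otimes\pi$ on which the real exponent is positive. For these roots, the denominator of $\gamma(s)=\ep(s)L(1-s)/L(s)$ is regular at $y=0$. For the other roots of that radical, the numerator is regular. So the local coefficient of $A(y)$ has the same order at $0$ as $\mathcal L_v(-y)$. We obtain
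\[
\Omega_{v,-y}\circ M_v^W(y)=c_v(y)\,\Omega_{v,y},\qquad c_v(0)=(-1)^{\ord_0\mathcal L_v}.
\]

\emph{Step 2: the global sign.} The $\gamma$-factors depend only on infinitesimal parameters. By (2) and the functional equation, on vectors spherical outside $S$ we have
\[
M(y,U\otimes\pi)=\frac{\mathcal L^S(-y)}{\mathcal L^S(y)}\bigotimes_{v\in S}M_v^W(y).
\]
Here $\mathcal L^S$ is the product of the analogous factors outside $S$. Put $\mathcal L=\prod_v\mathcal L_v$. Then $\Omega_0=\otimes_v\Omega_{v,0}$ satisfies $\Omega_0\circ M(0)=(-1)^{\ord_0\mathcal L}\,\Omega_0$. It remains to show that both factors of $\mathcal L$ have odd order at $0$.

\emph{Step 3: the factor $L(s,U,R)$.} The class $R(\tau[b])$ is a sum of blocks $\rho[j]$ with $j$ odd. The $L$-function of such a block is regular and nonzero at $s=1$ unless $\rho$ is trivial. If $\rho$ is trivial, it has a double pole for $j\ge3$ and a simple pole for $j=1$. Since the sign of $\tau[b]$ is opposite to that of $G$, the block $1[1]$ occurs exactly once. So the order is odd.

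\emph{Step 4: the Rankin--Selberg factor.} Put $\Lambda(s)=\prod_vL(s,\tau_v\otimes\phi_v)$. We need the sum of the orders of $\Lambda$ at $1-B,2-B,\dots,B+1$. At $B+1$ there is a simple pole, by (2) and the maximality of $b$. The remaining points are paired by the functional equation $s\mapsto1-s$, except possibly for $s=1/2$.

The order at $1/2$ is even. Indeed, the semisimple representation underlying $\psi$ has the sign of $G$, while its self-dual constituents have the opposite sign. So it has the form $Y\oplus Y^\vee$. By (1) and (2), the root number of $\Lambda$ is
\[
\prod_v\det(\tau_v\otimes X_v)(-1)=\prod_v\det(\tau_v\otimes Y_v)(-1)=1,
\]
where $X_v=Y_v$ outside $S$. So the total order is odd, as required.
\end{proof}

\section{Proofs of the main theorems}\label{sec.proof}

\subsection{The multiplicity formula}
Write $\Theta_\psi=\prod_{v\in S}\Theta_{\psi_v}$. For a symplectic member of $\EE(N)$, the set $\Psi_2(G)$ is twisted by $\chi$; this does not change the signs $\ep_{ij}$.

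\begin{thm}\label{stable}
Let $\psi$ be a sum of $r$ distinct self-dual blocks, unramified outside $S$, and let $G\in\EE(N)$ be simple. If $\psi\notin\Psi_2(G)$, then $T^G_\psi=I^G_\psi=0$. If $\psi\in\Psi_2(G)$, then
\begin{equation}\label{final}
T^G_\psi=\kappa_N2^{-r}e_\psi\Theta_\psi,\qquad I^G_\psi=m_\psi\sum_\pi\Theta_{\pi_S},
\end{equation}
where $\pi$ runs over the members of $\Pi_\psi(\ep_\psi)$ which are spherical outside $S$.
\end{thm}
\begin{proof}
We use induction on $r$. The assertion is clear for trivial groups. Let $t^G$ and $i^G$ be the asserted values of $T^G_\psi$ and $I^G_\psi$, and put $A_G=T^G_\psi-t^G$.

\emph{Step 1: standard endoscopy.} By \eqref{product} and Proposition \ref{arthur}, the terms of the first formula of Corollary \ref{compare} are indexed by partitions $\psi=\psi^+\boxplus\psi^-$ of the blocks. Those with $\psi^\pm\ne0$ are known by induction.

Suppose that $\psi\in\Psi_2(G)$. The partitions which contribute correspond to $s\in A_\psi^+$, and $e_{\psi^+}e_{\psi^-}=\ep_\psi(ss_\psi)$. Substitute the asserted value for every term and use \eqref{ECR2}. The result is
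\[
o(G)\kappa_N2^{-r}\sum_{\pi_S}\sum_{s\in A_\psi^+}\ep_\psi(ss_\psi)\pair{ss_\psi,\pi_S}\Theta_{\pi_S}.
\]
This equals $i^G$, because $o(G)\kappa_N2^{-r}|A_\psi^+|=m_\psi$. If $\psi\notin\Psi_2(G)$, the same substitution gives $0$. In both cases
\begin{equation}\label{difference}
I^G_\psi-i^G=\iota_GA_G.
\end{equation}
Thus $T^G_\psi$ is a combination of irreducible characters. By Corollary \ref{compare} and Proposition \ref{local}(4), $A_G$ is a combination of the $S_\phi$.

\emph{Step 2: twisted endoscopy.} Write $\psi=\psi_{\mathrm{sp}}\boxplus\psi_{\mathrm o}$ according to the signs of the blocks. If one part is zero, the non-simple terms in the second formula of Corollary \ref{compare} vanish by induction.

If both parts are nonzero, exactly one non-simple term survives. It equals $\kappa_N2^{-r}e_{\psi_{\mathrm{sp}}}e_{\psi_{\mathrm o}}\tl\Theta_\psi$ by \eqref{ECR1}. For blocks of opposite signs with $b_i+b_j$ odd, the representation $\tau_i\otimes\tau_j$ is orthogonal. Its global root number is $1$, since Poincar\'e duality on its $H^1$ is alternating. Hence $e_{\psi_{\mathrm{sp}}}e_{\psi_{\mathrm o}}=e_\psi$.

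In both cases, Proposition \ref{sign} and \eqref{ECR1} give
\[
\sum_{G\text{ simple}}A_G(f'_S)=0.
\]

\emph{Step 3: vanishing of $A_G$.} If $\psi$ has blocks of both signs, then all $i^G$ vanish. By \eqref{difference} and Lemma \ref{positive}(2), all $A_G$ vanish.

Otherwise $\psi\in\Psi_2(G)$ for a unique simple $G$. By comparing determinants, at most one other simple group $G^*$ can have $A_{G^*}\ne0$. If it does, then $N$ is even and $\{G,G^*\}=\{\SO_N,\SO_{N+1}\}$, both split.

Let $B$ be the largest exponent of $\psi$. Let $\PP$ be the set of parameters which violate condition (2) of Proposition \ref{parity} at some $v\in S$. It is saturated. By Proposition \ref{local}(3), $i^G$ involves no parameter in $\PP$, and $i^{G^*}=0$. So by \eqref{difference} and Lemma \ref{positive}(2), no $S_\phi$ with $\phi\in\PP$ occurs in $A_{G^*}$.

Suppose that $A_{G^*}\ne0$, and choose $S_\phi$ occurring in it with exponents of maximal norm. By Lemma \ref{positive}(1), $\phi$ is also a parameter for $G$. So each $\phi_v$ is both symplectic and orthogonal, and has the form $X_v\oplus X_v^\vee$.

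By maximality and \eqref{difference}, every member of $\Pi_\phi$ occurs in $I^{G^*}_\psi$. In particular the member with generic standard modules occurs. This contradicts Proposition \ref{parity}. Hence $A_{G^*}=0$, and then $A_G=0$ by Lemma \ref{positive}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{free} and Theorem \ref{stable}, the class of every discrete representation of $G$ lies in $\Psi_2(G)$. For $\psi\in\Psi_2(G)$, formula \eqref{final} and the linear independence of characters give the multiplicity of every representation which is spherical outside $S$. Let $S$ grow, and use Proposition \ref{local}(2).
\end{proof}

\subsection{Stability and uniqueness}\label{sec.stab}
It remains to remove the restriction to good transfers, and the dependence on the subsequence of fields.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $f$ be a function on $G(k)$ with vanishing stable orbital integrals. We claim that $S_\phi(f)=0$ for all $\phi$. This is clear for a torus, so let $G$ be semisimple. Realize it as the localization at a place $v$ of a classical group over a function field $F$.

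At another place $v_1$, choose a discrete parameter which is trivial on $\SL_2(\C)$. A suitable sum of distinct self-dual representations of dimension at most $2$ will do. Its packet contains a supercuspidal representation $\pi_1$. By Proposition \ref{local}(3), a cuspidal representation $\pi$ with $\pi_{v_1}\cong\pi_1$ has a parameter $\psi$ with all $b_i=1$. By Corollary \ref{compare} and Theorem \ref{stable}, the product $\Theta_\psi$ depends only on stable orbital integrals. Hence $S_{\psi_v}(f)=0$.

Form Poincar\'e series from a matrix coefficient of $\pi_1$ at $v_1$, an arbitrary test function at $v$, and a function of small support at a third place. On any given compact subset of $G(k)$, their matrix coefficients reproduce those of $L^2(G(k))$. So the components $\pi_v$ are dense in the tempered dual. Since $S_\phi(f)$ is a regular function on each family of parameters, the claim follows.

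Each $\Theta_\psi$ is a combination of the $S_\phi$, so it is stable. Any transfer differs from a good one by a function with vanishing stable orbital integrals. Hence \eqref{ECR1} and \eqref{ECR2} hold for all transfers.

Finally, by Proposition \ref{local}(4) and the linear independence of twisted standard characters, a stable virtual character is determined by its twisted transfer. So \eqref{ECR1} determines all the $\Theta_\psi$. Then \eqref{ECR2} determines the packets and pairings.
\end{proof}

\end{document}
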